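\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\I{\mathcal{I}}
\def\PP{\mathcal{P}}
\def\eps{\varepsilon}
\def\ip#1#2{\langle #1,#2\rangle}
\def\vf#1{\frac{\partial}{\partial #1}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Involutive distributions and twist maps without convex interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} We show that Moser's interpolation theorem for
monotone twist maps does not extend to two or more degrees of freedom.
Every symplectic twist map of $T^*\T^n$, $n\geq2$, with positive
definite twist can be perturbed so that it is not the time-one map of
any Hamiltonian with positive definite Hessian in the momenta. The
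changes in the map and in its twist matrix may be taken uniformly
small, and there are real-analytic examples whose twist matrix is
arbitrarily close to the identity. We also show that the time-one maps
of Tonelli Hamiltonians are nowhere dense among twist maps in the
$C^0$ topology.}

\section{Introduction}

A Hamiltonian system which is observed only at unit intervals of time
is a symplectic map. When the Hamiltonian is convex in the momenta its
equations are of second order, and over a short time the flow tilts
all the fibres of phase space in the same sense. Twist maps are the
discrete systems modelled on this behaviour. By a {\em twist function}
we mean a smooth function $S(q,Q)$ on $\R^n\times\R^n$, with
$S(q+k,Q+k)=S(q,Q)$ for $k\in\Z^n$, whose {\em twist matrix}
\[
M_{ij}=-\frac{\partial^2S}{\partial q_i\partial Q_j}
\]
satisfies $\ip{\xi}{M\xi}\geq c|\xi|^2$ for some constant $c>0$ (see
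\cite{MMS,Gole}). The matrix $M$ need not be symmetric. The equations
\begin{equation}\label{gen}
p=-\partial_qS(q,Q),\qquad P=\partial_QS(q,Q)
\end{equation}
define a diffeomorphism $(q,p)\mapsto(Q,P)$ of $T^*\R^n$, with
$\partial Q/\partial p=M^{-1}$. The induced map of $T^*\T^n$ is the
{\em twist map} generated by $S$.

A smooth Hamiltonian $H(t,x,p)$ on $[0,1]\times T^*\T^n$ will be called
{\em optical} if $H_{pp}$ is positive definite and all solutions of
Hamilton's equations extend to $[0,1]$. It is a {\em Tonelli}
Hamiltonian if in addition it is superlinear in $p$ and extends
smoothly with period~1 in $t$. We say that $S$ is {\em of optical
type}, or {\em of Tonelli type}, if its twist map is the time-one map
of a Hamiltonian of the corresponding kind. Twist maps and Tonelli
systems have closely parallel variational theories, and one would like
to know whether the first are simply special cases of the second. Is
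every twist function of Tonelli type, or at least of optical type?

For one degree of freedom Moser \cite{Moser} proved in 1986 that every
smooth area-preserving monotone twist map of the annulus can be
interpolated by a convex Hamiltonian. Bialy and Polterovich extended
the construction to any $n$ under the assumption that $M$ is symmetric
(see \cite{BP}, and the account in \cite[Chapter~7]{Gole}). For
$n\geq2$ that assumption is a system of partial differential equations
for $S$, so it is rarely satisfied. The Hamiltonian interpolations
given in \cite{Gole} for the non-symmetric case are not guaranteed to
be convex. To our knowledge the general question has remained open.

In this paper we answer it in the negative for every $n\geq2$.
Moreover, no pinching condition can take the place of symmetry. Any
twist function can be made non-optical by a perturbation which is
supported near one point (and its translates), and which is uniformly
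small together with its first derivatives and its twist matrix.

We take our approach from Mestdag and Crampin \cite{MC}, who ask when
a given vector field $F$ is of second-order type. Their answer is
expressed in terms of an involutive distribution $\V$ of dimension
$n$. Suppose that $\W=\V+[F,\V]$ is involutive of dimension $2n$, that
$F$ is nowhere in $\W$, and that $[F,\W]\subset\W$. Then $F$ is
locally a time-dependent second-order differential equation field, and
the leaves of $\V$ are its velocity spaces \cite[Theorem~1]{MC}. The
second-order structure therefore resides in $\V$. This suggests
reversing the interpolation problem. Instead of fixing the fibres of
$T^*\T^n$ and searching for a vector field, we fix the vector field and
search for the distribution. The leaves of that distribution must
satisfy two conditions in which the Hamiltonian does not appear, and we
construct functions $S$ for which the required leaves do not exist.

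In Section~2 we derive these conditions and show that they survive
passage to limits. In Section~3 we construct the obstruction. It rests
on Ornstein's discovery \cite{Orn} that the pure second derivatives of
a function of two variables do not control the mixed one in $L^1$. The
main theorem is stated in Section~4, with some consequences, among
them one for boundary distance functions of Finsler metrics. In the
last section we give a more elementary family of examples, which shows
in another way why the symmetry of $M$ matters.

\section{Induced distributions}

Let $S$ be of optical type, with Hamiltonian $H$, and lift the flow to
$T^*\R^n$. The lifted time-one map differs from the map (\ref{gen}) by
a translation through some $k\in\Z^n$. On replacing $H$ by
$H(t,x+tk,p)-\ip{k}{p}$, which is optical or Tonelli whenever $H$ is,
we may assume that $k=0$.

On $[0,1]\times T^*\R^n$ consider the vector field
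\[
F=\vf{t}+\sum_i\left(H_{p_i}\vf{x_i}-H_{x_i}\vf{p_i}\right)
\]
and the involutive distribution $\V$ spanned by the
$\partial/\partial p_i$. The nonsingularity of $H_{pp}$ says exactly
that $\V+[F,\V]=\ker dt$, so we are in the situation of \cite{MC}. By
(\ref{gen}) there is just one integral curve of $F$ with given end
points $x(0)=q$ and $x(1)=Q$. We may therefore use $t$ and $z=(q,Q)$ as
global coordinates. In these coordinates $F=\partial/\partial t$,
while $\V$ becomes a smooth family $\V_t$ of involutive distributions
on $\R^{2n}$, with
\[
\V_0=\ker dq,\qquad \V_1=\ker dQ.
\]
A leaf of $\V_t$ consists of all the solutions which pass through a
given position at time $t$.

\begin{prop}\label{conditions}
For each $t\in[0,1]$, the following hold on $\V_t$:
\begin{align}
&\sum_{i,j}M_{ij}\,dq_i\wedge dQ_j=0,\label{lag}\\
&\ip{\delta q}{M\delta Q}\leq0
\quad\mbox{for every vector }(\delta q,\delta Q).\label{cone}
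\end{align}
\end{prop}

\begin{proof}
The 2-form in (\ref{lag}) is $\sum dq_i\wedge dp_i$. The flow preserves
the symplectic form and the fibres of $T^*\R^n$ are Lagrangian, so
(\ref{lag}) holds.

Along the solution labelled by $z$, the linearized equations have a
quadratic Hamiltonian which is strictly convex in the momenta. Let
$\I_z$ be twice the action of the corresponding quadratic Lagrangian.
On $H^1$ paths vanishing at both ends, $\I_z$ is the sum of a coercive
form and a compact one. It is nondegenerate there, because a Jacobi
field is determined by its end values $(\delta q,\delta Q)$. Its index
is therefore locally constant in $z$, and hence constant.

To see that the index is zero it is enough to examine one solution.
Choose $R$ so that all solutions starting on the zero section remain in
$|p|<R$. Let $\chi(p)$ be a smooth function equal to 1 for
$|p|\leq R+1$ and to 0 for $|p|\geq R+2$. Let $\psi$ be a smooth convex
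function which vanishes on $(-\infty,R^2]$, has positive derivative on
$(R^2,\infty)$, and is affine for large arguments. For large $\lambda$
the Hamiltonian $\chi H+\lambda\psi(|p|^2)$ has positive definite
Hessian in $p$ and is quadratic at infinity. Its Lagrangian action
attains a minimum over all curves $[0,1]\to\T^n$ with free end points.
The minimizer is a smooth extremal with $p(0)=0$, so it is a solution
for $H$ as well, and its second variation is nonnegative. Thus $\I_z$
is positive definite on paths vanishing at both ends, for every $z$.

It follows that the Jacobi field $J$ with end values
$(\delta q,\delta Q)$ minimizes $\I_z$ among paths with these end
values. Integrating by parts and using (\ref{gen}), we find
\[
\I_z(J)=\ip{\delta P}{\delta Q}-\ip{\delta p}{\delta q}
=\ip{\delta q}{S_{qq}\delta q}-2\ip{\delta q}{M\delta Q}
+\ip{\delta Q}{S_{QQ}\delta Q}.
\]
If $(\delta q,\delta Q)\in\V_t$ then $J(t)=0$. Changing the sign of $J$
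on $[t,1]$ gives a path with the same value of $\I_z$ and with end
values $(\delta q,-\delta Q)$. Comparing it with the Jacobi field
having those end values, we obtain (\ref{cone}).
\end{proof}

The distributions $\ker((1-t)dq+t\,dQ)$, which describe uniform motion
in straight lines, always satisfy (\ref{cone}) and the hypotheses of
\cite{MC}. They satisfy (\ref{lag}) for all $t$ if and only if $M$ is
symmetric. So the difficulty in general is to meet both conditions at
once.

We write $v=Q-q$ throughout. Consider any smooth function $S$, not
necessarily periodic, on a region where its twist matrix satisfies
\begin{equation}\label{bounds}
\ip{\xi}{M\xi}\geq c|\xi|^2,\qquad |M|\leq C.
\end{equation}
For a twist function such bounds hold, by periodicity, wherever $v$ is
bounded. Condition (\ref{cone}) gives
$c|\delta q|^2\leq-\ip{\delta q}{M\delta v}$, and so
\begin{equation}\label{lip}
|\delta q|\leq (C/c)\,|\delta v|.
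\end{equation}
We shall therefore use $v$ as a parameter on the leaves. This is
Minty's device for monotone sets \cite{Minty}; compare \cite{MPW}.

Let $D\subset\R^n$ be a closed ball or cube. A {\em sheet} for $S$ over
$D$ is a Lipschitz map $v\mapsto z(v)=(q(v),Q(v))$, with
$Q(v)-q(v)=v$, such that (\ref{lag}) and (\ref{cone}) hold almost
everywhere on the image of its derivative. Its Lipschitz constant is
controlled by (\ref{lip}). Now let $z_0=(q_0,Q_0)$, and let $D$ be a
ball centred at $v_0=Q_0-q_0$. There are two trivial sheets through
$z_0$, namely $q\equiv q_0$ and $Q\equiv Q_0$. A {\em pencil} at $z_0$
over $D$ is a set of sheets through $z_0$ which contains both trivial
sheets and is connected in the uniform topology.

Suppose again that $S$ is of optical type. By (\ref{lip}), $\V_t$ is
the horizontal distribution of a connection on the fibration
$v:\R^{2n}\to\R^n$, and horizontal lifts of segments cannot escape to
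infinity. The connection is flat, since $\V_t$ is involutive, so each
leaf is a graph over the whole of $\R^n$. The leaf through $z_0$ is
obtained by lifting the segments issuing from $v_0$, that is, by
solving ordinary differential equations which depend smoothly on $t$.
For $t=0$ and $t=1$ it is a trivial sheet. This proves the next
statement.

\begin{prop}\label{leaves}
If $S$ is of optical type, the leaves of $\V_t$ through $z_0$ are
smooth graphs $z_t:\R^n\to\R^{2n}$ depending continuously on $t$. Their
restrictions to any ball centred at $v_0$ form a pencil.
\end{prop}

Our next task is to pass to limits, for which we need two lemmas.

\begin{lem}\label{compact}
Let $z^j$ be sheets over $D$ for functions $S_j$, uniformly bounded and
uniformly Lipschitz. Suppose that the twist matrices of the $S_j$
converge locally uniformly to that of $S$, and that the latter
satisfies (\ref{bounds}) on bounded sets. Then a subsequence of the
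$z^j$ converges uniformly to a sheet for $S$.
\end{lem}

\begin{proof}
Take a uniformly convergent subsequence, with limit $z$. Its
derivatives converge weakly, and the twist matrices evaluated along
$z^j$ converge uniformly to $M(z)$. The forms
$dq_i\wedge dQ_l=d(q_i\,dQ_l)$ converge as distributions and are
bounded, so they converge weakly. This gives (\ref{lag}). For a fixed
vector $\xi$ and a test function $\rho\geq0$, the integral
$\int\rho\,\ip{y}{M(z)(y+\xi)}\,dv$ is a continuous convex function of
$y\in L^2$, and is therefore weakly lower semicontinuous. Taking for
$y$ the derivative of $q$ in the direction $\xi$ gives (\ref{cone}).
\end{proof}

We say that a set has the {\em exchange property} for $S$ if
\begin{equation}\label{exchange}
\sum_{i=1}^m S(q^{i+1},Q^i)\leq\sum_{i=1}^m S(q^i,Q^i),
\qquad q^{m+1}=q^1,
\end{equation}
for any finitely many of its points $(q^i,Q^i)$. In the language of
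optimal transport, this is cyclical monotonicity for the cost $-S$. For
two points it reads
\begin{equation}\label{chord}
\ip{\Delta q}{\bar M\Delta Q}\leq0,
\end{equation}
where $\bar M$ is the average of $M$ over the product of the segments
$[q^1,q^2]$ and $[Q^1,Q^2]$.

\begin{lem}\label{exch}
If the image of a Lipschitz map defined on a ball has the exchange
property, then (\ref{lag}) and (\ref{cone}) hold almost everywhere on
the image of its derivative.
\end{lem}

\begin{proof}
At a point of differentiability (\ref{chord}) gives (\ref{cone}). Next
apply (\ref{exchange}) to finer and finer subdivisions of the image of
a closed polygon. In the limit $\oint\ip{\partial_qS}{dq}\leq0$, and on
reversing the orientation we get equality. The pull-back of
$\ip{\partial_qS}{dq}$ is therefore exact. Its exterior derivative is
the pull-back of the form in (\ref{lag}).
\end{proof}

\begin{prop}\label{limits}
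Let $S$ and $S_j$ be twist functions. Suppose that either
\begin{enumerate}
\item the $S_j$ are of optical type, and their twist matrices converge
locally uniformly to that of $S$; or
\item the $S_j$ are of Tonelli type, and $S_j\to S$ locally uniformly.
\end{enumerate}
Then $S$ has a pencil at every point $z_0$, over every ball $D$ centred
at $v_0$.
\end{prop}

\begin{proof}
By periodicity the convergence is uniform wherever $v$ is bounded. Let
$z^j_t$ be the leaves of Proposition~\ref{leaves} for $S_j$, restricted
to $D$. We claim that every sequence of these with $j\to\infty$ has a
subsequence converging uniformly to a sheet for $S$. In the first case
this follows from (\ref{lip}) and Lemma~\ref{compact}.

In the second case we use Tonelli's theorem in the following form
\cite{Mather}: for a Tonelli system, any two points of $\R^n$ are
joined in a prescribed time interval by a curve of least action, and
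this curve solves the Euler--Lagrange equations. Here there is only one
solution from $q$ to $Q$ on $[0,1]$, so every solution is a minimizer.
By (\ref{gen}) and the first variation formula, its action is
$S_j(q,Q)$ up to a fixed constant. If several solutions pass through
the same position at time $t$, we may permute their initial portions
cyclically without changing the total action. This is the familiar
crossing argument of Aubry--Mather theory, and it shows that each leaf
has the exchange property for $S_j$.

Consequently there are numbers $\eta_j\to0$ such that any two points of
$z^j_t$ with $|\Delta q|\leq1$ satisfy
$\ip{\Delta q}{\bar M\Delta Q}\leq\eta_j$, where $\bar M$ is formed
from $S$. With constants $c,C$ depending only on $S$ and $D$, this gives
\[
|\Delta q|\leq(C/c)|\Delta v|+(\eta_j/c)^{1/2}.
\]
If $|\Delta v|\leq c/(2C)$ and $j$ is large, the value $|\Delta q|=1$
is excluded. By continuity along segments the estimate then holds for
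all pairs with $|\Delta v|\leq c/(2C)$. The Arzel\`a--Ascoli argument
now gives a subsequence converging uniformly to a Lipschitz map. The
limit has the exchange property for $S$, and is a sheet by
Lemma~\ref{exch}. The claim is proved.

Let $\PP$ be the set of all the limits so obtained. It is compact and
contains both trivial sheets. Suppose it were the union of two nonempty
compact sets $\PP_0,\PP_1$ at distance $2\eta>0$, with the sheet
$q\equiv q_0$ in $\PP_0$. For infinitely many $j$ the path
$t\mapsto z^j_t$ starts in $\PP_0$ and comes within $\eta$ of $\PP_1$.
It therefore contains a point at distance exactly $\eta$ from $\PP_0$.
A limit of such points lies in $\PP$ but in neither part, which is
absurd. So $\PP$ is a pencil.
\end{proof}

\section{A local obstruction}

From now on $n\geq2$. We measure perturbations of $S$ by
\[
\|\varphi\|=\sup|\varphi|+\sup|d\varphi|
+\sup|\partial_q\partial_Q\varphi|.
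\]

We begin with a one-sided form of Ornstein's non-inequality \cite{Orn}.
The phenomenon was established for separately convex functions by
Conti, Faraco and Maggi \cite{CFM}, and Riesz products were applied to
such questions by Kazaniecki and Wojciechowski \cite{KW}. We include a
short proof of the periodic version that we need.

\begin{lem}\label{riesz}
For every $R>0$ there are real trigonometric polynomials $u(a,b)$ and
$w(a,b)$ on $\T^2$ such that
\[
u_{aa}\geq-1,\qquad u_{bb}\geq-1,\qquad |w_{ab}|\leq1,\qquad
\int_{\T^2}u_{ab}w_{ab}\geq R.
\]
\end{lem}

\begin{proof}
Take integers $N\geq1$ and $L\geq3$. Put
$c_j=\cos 2\pi L^j(a+(-1)^jb)$, and $c_J=\prod_{j\in J}c_j$ for
$J\subset\{1,\ldots,N\}$. The frequencies of $c_J$ are
\[
\sum_{j\in J}\pm L^j(1,(-1)^j),
\]
and different choices of $J$ and of the signs give different
frequencies. So the $c_J$ are orthogonal, and $\int c_J^2=2^{-|J|}$.
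For nonempty $J$ both components of each frequency are nonzero, and
their ratio tends to $(-1)^{\max J}$ as $L\to\infty$.

Let $\eps_j=(-1)^j/\sqrt N$. By dividing Fourier coefficients we may
define $u$ and $w$, involving only these nonzero frequencies, by
\[
u_{aa}=\prod_{j=1}^N(1+c_j)-1,\qquad
w_{ab}=\mathop{\rm Im}\prod_{j=1}^N(1+i\eps_jc_j).
\]
Then $u_{aa}\geq-1$ and $|w_{ab}|\leq(1+1/N)^{N/2}<2$. Put
$g=\sum_{J\neq\emptyset}(-1)^{\max J}c_J$. As $L\to\infty$ with $N$
fixed, $u_{bb}-u_{aa}$ and $u_{ab}-g$ tend uniformly to zero. Grouping
the sets $J$ according to their largest element, we find
\[
\int g\,w_{ab}
=\mathop{\rm Im}\sum_{j=1}^N(-1)^j\frac{i\eps_j}{2}
\prod_{l<j}\Big(1+\frac{i\eps_l}{2}\Big)
=\frac{1}{2\sqrt N}\sum_{j=1}^N\mathop{\rm Re}
\prod_{l<j}\Big(1+\frac{i\eps_l}{2}\Big).
\]
Consecutive factors in the last product are complex conjugates, so its
real part is at least~1. Hence $\int g\,w_{ab}\geq\sqrt N/2$. If first
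$N$ and then $L$ are chosen large enough, $u/2$ and $w/2$ have the
required properties.
\end{proof}

For each positive integer $k$, apply the lemma with $R=k^2$ and divide
$w$ by $k$. Suppressing the dependence on $k$ in the functions, we have
\begin{equation}\label{uw}
u_{aa},u_{bb}\geq-1,\qquad |w_{ab}|\leq1/k,\qquad
u_{ab}w_{ab}=m_k+A_a+B_b,
\end{equation}
where $m_k\geq k$ is a constant and $A,B$ are trigonometric
polynomials. These relations are preserved if we replace $u$ and $w$ by
$\ell^{-2}u(\ell a,\ell b)$ and $\ell^{-2}w(\ell a,\ell b)$, and $A$
and $B$ by $\ell^{-1}A(\ell a,\ell b)$ and $\ell^{-1}B(\ell a,\ell b)$.
By taking $\ell$ large we can therefore make $w$, $dw$, $du$, $A$ and
$B$ as small as we please.

We shall use two copies of $w$, each in its own region. Let $U_1$ and
$U_2$ be the subsets of the open unit square in the $(v_1,v_2)$-plane
on which $\sin2\pi(v_1+v_2)$ is respectively positive and negative.
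Choose smooth functions $\chi_{1k},\chi_{2k}$, with values in $[0,1]$
and compact supports in $U_1,U_2$, such that $\chi_{ik}=1$ on any given
compact subset of $U_i$ once $k$ is large. Fix also a smooth compactly
supported function $\kappa:\R^{2n}\to[0,1]$, equal to 1 for
$|z|\leq6\sqrt n$. Set
\[
\varphi_k=\kappa(z)\big(\chi_{1k}(v_1,v_2)\,w(q_2,Q_1)
+\chi_{2k}(v_1,v_2)\,w(q_1,Q_2)\big).
\]
The only second derivative of $w$ which occurs in
$\partial_q\partial_Q\varphi_k$ is $w_{ab}$. We may therefore choose
$\ell$, depending on $k$, so that
\[
\|\varphi_k\|\leq2/k,\qquad |du|,\ |A|,\ |B|\leq1.
\]

\begin{prop}\label{model}
For all sufficiently large $k$, the function $-\ip{q}{Q}+\varphi_k$ has
no sheet over $[0,1]^n$ with $z(0)=0$ and $Q_1(e_1)=\frac12$, where
$e_1=(1,0,\ldots,0)$.
\end{prop}

\begin{proof}
Suppose that there are such sheets for infinitely many $k\geq4$. Since
$|M-I|\leq\frac12$, (\ref{lip}) gives $|\delta q|\leq3|\delta v|$. So
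the sheets are uniformly Lipschitz and lie in $|z|\leq5\sqrt n$, where
$\kappa=1$.

1.\ We first reduce to $n=2$. Where $\kappa=1$ the twist matrix is
block diagonal, consisting of a $2\times2$ block which depends only on
$(q_1,q_2,Q_1,Q_2)$, and an identity block. On a slice where
$v_3,\ldots,v_n$ are constant we have $dq_i=dQ_i$ for $i\geq3$. These
coordinates thus contribute nothing to (\ref{lag}), and a sum of
squares to the left side of (\ref{cone}). On almost every slice,
therefore, $(q_1,q_2,Q_1,Q_2)$ is a sheet over the unit square for the
corresponding function with $n=2$. Choose such slices tending to
$v_3=\cdots=v_n=0$ as $k\to\infty$. By Lemma~\ref{compact} a
subsequence of the resulting sheets converges uniformly to a sheet for
$-\ip{q}{Q}$ over $[0,1]^2$, with
\begin{equation}\label{half}
Q_1(1,0)-Q_1(0,0)=\tfrac12.
\end{equation}

2.\ We next derive an estimate on the $k$th sheet. We compare 2-forms
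by means of the orientation $dv_1\wedge dv_2$. Let
$\Theta=\partial Q/\partial v$, so that
$\partial q/\partial v=\Theta-I$. If $\lambda$ is a real eigenvalue of
$\Theta$, with eigenvector $\xi$, then (\ref{cone}) gives
$\lambda(\lambda-1)\ip{\xi}{M\xi}\leq0$, so that $0\leq\lambda\leq1$.
Nonreal eigenvalues occur in conjugate pairs. In either case
$\det\Theta\geq0$ and $\det(\Theta-I)\geq0$, that is,
\begin{equation}\label{signs}
dq_1\wedge dq_2\geq0,\qquad dQ_1\wedge dQ_2\geq0.
\end{equation}

Let $\rho\geq0$ be a test function supported in $U_1$, and take $k$ so
large that $\chi_{1k}=1$ near its support. Write $a=q_2$ and $b=Q_1$.
Over the support of $\rho$, condition (\ref{lag}) is
\[
dq_1\wedge dQ_1+dq_2\wedge dQ_2=w_{ab}\,da\wedge db.
\]
It follows that
\[
d(u_b\,dQ_2-u_a\,dq_1)=u_{aa}\,dq_1\wedge dq_2+u_{bb}\,dQ_1\wedge dQ_2
+u_{ab}w_{ab}\,da\wedge db.
\]
Since the sheet is Lipschitz, this identity holds in the sense of
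distributions. Using (\ref{uw}) and (\ref{signs}) we obtain
\[
m_k\,dq_2\wedge dQ_1\leq dq_1\wedge dq_2+dQ_1\wedge dQ_2+d\alpha,
\]
where $\alpha=u_b\,dQ_2-u_a\,dq_1-A\,db+B\,da$. The 1-form $\alpha$ is
bounded independently of $k$, and so are the first two terms on the
right. Multiplying by $\rho$ and integrating by parts, we see that
$m_k\int\rho\,dq_2\wedge dQ_1$ is bounded above independently of $k$.
But $m_k\to\infty$, and the forms $dq_2\wedge dQ_1$ converge weakly.
On the limit sheet, therefore, $dq_2\wedge dQ_1\leq0$ almost everywhere
in $U_1$.

3.\ On the limit sheet $M=I$. So (\ref{lag}) says that $\Theta$ is
symmetric, and (\ref{cone}) that $0\leq\Theta\leq I$. Now
\[
dq_2\wedge dQ_1=\big(\Theta_{12}^2+\Theta_{11}(1-\Theta_{22})\big)\,
dv_1\wedge dv_2,
\]
and both terms in the bracket are nonnegative. Hence both vanish almost
everywhere in $U_1$. The same argument applies in $U_2$, with the
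indices 1 and 2 interchanged. In particular $\Theta_{12}=0$ almost
everywhere in the square. Thus $Q_1$ depends only on $v_1$, and $Q_2$
only on $v_2$. Their derivatives $\theta_1,\theta_2$ take values in
$[0,1]$, and almost everywhere
\begin{equation}\label{product}
\theta_1(v_1)\big(1-\theta_2(v_2)\big)=0\ \mbox{ in }U_1,\qquad
\big(1-\theta_1(v_1)\big)\theta_2(v_2)=0\ \mbox{ in }U_2.
\end{equation}

By (\ref{half}), each of the sets $\{\theta_1>0\}$ and $\{\theta_1<1\}$
has measure at least $\frac12$. The same is true of at least one of
$\{\theta_2<1\}$ and $\{\theta_2>0\}$. By (\ref{product}) there are
therefore sets $X,Y\subset[0,1]$, each of measure at least $\frac12$,
such that $X\times Y$ meets one of $U_1,U_2$ in a null set. Regard $X$
and $Y$ as subsets of $\R/\Z$. The continuous function
$s\mapsto|X\cap(s-Y)|$ then vanishes on an interval. For $s$ in that
interval, $X$ and $s-Y$ are complementary up to null sets, and both
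have measure $\frac12$. So $Y$ is invariant, up to null sets, under all
small translations. Its measure must then be 0 or 1, which is a
contradiction.
\end{proof}

Any smooth function is nearly quadratic on a small scale, and this
allows us to transplant the obstruction.

\begin{thm}\label{local}
Let $S$ be smooth and satisfy (\ref{bounds}) on an open neighbourhood
$O$ of $z_0\in\R^{2n}$, $n\geq2$. Let $D$ be a closed ball centred at
$v_0$, and let $\eps>0$. There is a smooth function $\varphi$,
supported within distance $\eps$ of $z_0$ and with $\|\varphi\|<\eps$,
such that $S+\varphi$ has no pencil in $O$ at $z_0$ over $D$.
\end{thm}

\begin{proof}
We are free to decrease $\eps$. We may also shrink $D$, since the
restriction of a pencil is a pencil. Take $\eps<c/2$, so that the sheets
for all the functions $S+\varphi$ with $\|\varphi\|<\eps$ have a common
Lipschitz constant. Let $M_0=M(z_0)$, and choose $\sigma>0$ such that
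\[
|\delta q|^2+|M_0\delta Q|^2\geq3\sigma|\delta Q-\delta q|^2
\]
for all vectors. If $D$ and $\eps$ are small enough, (\ref{cone}) gives
$\ip{\delta q}{M_0\delta Q}\leq\sigma|\delta v|^2$ almost everywhere on
every such sheet through $z_0$. For fixed $\delta v$ the left side is a
convex function of $\delta q$. By Jensen's inequality on almost every
segment, and then by continuity, the same inequality holds for all
chords of the sheet. Hence
\[
|M_0\Delta Q-\Delta q|^2\geq\sigma|\Delta v|^2.
\]
So $y=M_0(Q-Q_0)-(q-q_0)$ is a bi-Lipschitz parameter on each sheet,
with uniform constants. By invariance of domain its range contains a
ball about 0 whose radius is independent of the sheet.

Fix $k\geq4$ so large that Proposition~\ref{model} applies and
$\|\varphi_k\|\,|M_0|<\eps/2$. For $r>0$ introduce coordinates
$(\tilde q,\tilde Q)$ by
\[
q=q_0+r\tilde q,\qquad Q=Q_0+rM_0^{-1}\tilde Q,
\]
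and put $\varphi^r=r^2\varphi_k(\tilde q,\tilde Q)$. For small $r$ this
function has the required support, and $\|\varphi^r\|<\eps$. In the new
coordinates the twist matrix of $r^{-2}(S+\varphi^r)$ is
$MM_0^{-1}-\partial_{\tilde q}\partial_{\tilde Q}\varphi_k$. As
$r\to0$ it converges locally uniformly to the twist matrix of
$-\ip{\tilde q}{\tilde Q}+\varphi_k$.

Suppose that $S+\varphi^r$ has a pencil for arbitrarily small $r$.
Conditions (\ref{lag}) and (\ref{cone}) are preserved by the change of
coordinates and by bi-Lipschitz changes of parameter, and
$\tilde Q-\tilde q=y/r$. So for small $r$ each member of the pencil
gives a sheet over $[0,1]^n$ through the origin in the new coordinates,
with a Lipschitz constant independent of $r$. By the uniform
bi-Lipschitz bounds, the number $\tilde Q_1(e_1)$ depends continuously
on the member chosen. It equals 1 on one trivial sheet and 0 on the
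other, so it equals $\frac12$ on some member. Letting $r\to0$ and
applying Lemma~\ref{compact}, we obtain a sheet of the kind excluded by
Proposition~\ref{model}.
\end{proof}

\section{Global consequences}

We now return to twist functions. Given a twist function $S$ and a
point $z_0$, let $O$ be the open ball of radius $\frac12$ about $z_0$,
and suppose without loss of generality that
$\eps<\min(\frac14,\frac c2)$. By (\ref{lip}) we can choose $D$ so
small that every sheet over $D$ through $z_0$, for every $S'$ with
$\|S'-S\|<\eps$, lies in $O$. Take $\varphi$ from
Theorem~\ref{local}, and put
\[
S'(q,Q)=S(q,Q)+\sum_{k\in\Z^n}\varphi(q+k,Q+k).
\]
The terms of the sum have disjoint supports, and only the support of
the term with $k=0$ meets $O$. So $S'$ is a twist function with no
pencil at $z_0$ over $D$. Together with Propositions~\ref{leaves}
and~\ref{limits}, this gives our main result.

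\begin{thm}\label{main}
Let $S$ be a twist function in $n\geq2$ degrees of freedom, let
$z_0\in\R^{2n}$, and let $\eps>0$. There is a twist function $S'$, with
$\|S'-S\|<\eps$ and equal to $S$ outside the $\eps$-neighbourhoods of
the points $z_0+(k,k)$, $k\in\Z^n$, which has the following properties.
\begin{enumerate}
\item The twist map of $S'$ is not the time-one map of any optical
Hamiltonian.
\item The twist matrix of $S'$ is not a locally uniform limit of twist
matrices of functions of optical type.
\item The function $S'$ is not a locally uniform limit of twist
functions of Tonelli type.
\end{enumerate}
\end{thm}

The first statement assumes neither periodicity in time nor any growth
condition on the Hamiltonian. The other two show that the obstruction
is stable.

\begin{cor}
For every $n\geq2$ and $\eps>0$ there is a real-analytic twist function
$\frac12|Q-q|^2+\varphi$, with $\|\varphi\|<\eps$, which is not of
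optical type. In particular its twist matrix is everywhere within
$\eps$ of the identity.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to $S=\frac12|Q-q|^2$, with $\eps<\frac12$,
and convolve $S'-S$ with a narrow Gaussian. This preserves periodicity,
does not increase the norm, and produces a real-analytic function. As
the width of the Gaussian tends to zero the twist matrices converge
uniformly to that of $S'$, so the second statement of the theorem
applies.
\end{proof}

\begin{cor}
For $n\geq2$, the twist maps which are time-one maps of Tonelli
Hamiltonians form a nowhere dense subset of the space of twist maps,
with the topology of locally uniform convergence.
\end{cor}

\begin{proof}
A lifted twist map is the composite of the homeomorphisms
$(q,p)\mapsto(q,Q)$ and $(q,Q)\mapsto(Q,P)$. Inversion of
homeomorphisms of $\R^{2n}$ is continuous for locally uniform
convergence. So by (\ref{gen}) a sequence of twist maps converges to a
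twist map if and only if, for suitable lifts, the differentials of the
generating functions converge locally uniformly. In that case the
functions themselves converge, after addition of constants. The maps
given by Theorem~\ref{main} are therefore dense, and by its third
statement they lie outside the closure of the subset in question.
\end{proof}

Theorem~\ref{local} is local, so it is not tied to the torus. Recall
that a Finsler metric on a closed ball is {\em simple} if the boundary
is strictly convex and any two points are joined by a unique geodesic,
which is minimizing and has no conjugate points. Burago and Ivanov
\cite{BI} showed that a smoothly small perturbation of the boundary
distance function of such a metric, supported away from the diagonal,
is again the boundary distance function of a simple Finsler metric. In
dimensions three and higher, smallness of the first derivatives and
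the mixed second derivatives is not enough.

\begin{cor}
Let $d_0$ be the Euclidean distance between points of the unit sphere
in $\R^{n+1}$, $n\geq2$. There are smooth symmetric functions $\psi$,
supported away from the diagonal and arbitrarily small together with
their first and mixed second derivatives, such that $d_0+\psi$ is not
the boundary distance function of any simple Finsler metric on the
ball.
\end{cor}

\begin{proof}
Near the south and north poles use the orthogonal projections $q$ and
$Q$ onto the equatorial plane as coordinates. Then
$d_0=2-\frac14|q+Q|^2+O(|z|^4)$, so (\ref{bounds}) holds on a product
$O$ of small balls about $z_0=0$. Choose $D$ so small that, for all
small perturbations, the bound (\ref{lip}) keeps lifts of radii of $D$
starting at $z_0$ in a compact subset of $O$. Take $\varphi$ from
Theorem~\ref{local}, and let $\psi$ be the sum of $\varphi$ and its
image under interchange of the two boundary points.

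Suppose that $d_0+\psi$ comes from a simple metric. For an interior
point $x$ of the geodesic from the south pole to the north pole, the
pairs of end points of the geodesics through $x$ form a compact smooth
$n$-manifold $\Lambda_x$ containing $z_0$. It has the exchange
property, by the triangle inequality. By Lemma~\ref{exch} and
(\ref{lip}) it contains a sheet over $D$ through $z_0$, and by
(\ref{chord}) this sheet is unique. Since the sheets are uniformly
Lipschitz, uniqueness implies that they depend continuously on $x$.
Geodesics meet the boundary only at their end points, so as $x$ tends
to either pole the sheets tend to the corresponding trivial sheet. We
thus obtain a pencil, which is a contradiction.
\end{proof}

Our perturbations are not small in $C^2$, because the norm
$\|\cdot\|$ does not control $S_{qq}$ or $S_{QQ}$. We do not know
whether every twist function sufficiently $C^2$-close to
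$\frac12|Q-q|^2$ is of optical type. Nor do we know whether the maps of
Theorem~\ref{main} can be symplectically conjugate to time-one maps of
optical Hamiltonians.

\section{An elementary example}

If one does not insist that the change in the twist matrix be small,
Ornstein's phenomenon can be avoided. It is then enough to modify the
kinetic energy. Take for instance
\[
S(q,Q)=\tfrac12|Q-q|^2+\mu\sin2\pi(q_1+Q_2),\qquad 0<4\pi^2\mu<1.
\]
All we shall use is that $S$ is a twist function whose twist matrix
fails to be symmetric at some point $z_0$.

Let $D$ be the closed unit ball about $v_0$. Enumerate as
$\ell_1,\ell_2,\ldots$ the lines joining pairs of points of a countable
dense subset of $D$, and set
\[
K_j(v)=j^{-2}\sum_{i=1}^j
\big(j^{-8}+\mathop{\rm dist}(v,\ell_i)^2\big)^{1/2}.
\]
The function $K_j$ is smooth and convex, and $|dK_j|\leq1/j$. For
$i\leq j$ its Hessian satisfies $K_j''\geq j^2\pi_i$ along $\ell_i$,
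where $\pi_i$ is the orthogonal projection onto the directions
perpendicular to $\ell_i$. The function $S_j=S+K_j(Q-q)$ is a twist
function, with twist matrix $M+K_j''$.

Suppose that $S_j$ is of optical type for infinitely many $j$. For each
of these, Proposition~\ref{leaves} and the intermediate value theorem
provide a leaf through $z_0$ with
\[
\ip{q(v_0+e_1)-q_0}{e_1}=-\tfrac12.
\]
Consider a segment in $D$ with unit direction $e$. Denote
differentiation along it by a dot, and put $m=\dot q+\frac12e$. Since
$\dot Q=\dot q+e$, condition (\ref{cone}) becomes
\[
\ip{\dot q}{M(\dot q+e)}+\ip{m}{K_j''m}\leq\tfrac14\ip{e}{K_j''e}.
\]
The first term on the left is at least
$\frac12c|\dot q|^2-C^2/(2c)$, and the second is nonnegative. The
integral of the right side along the segment is at most $1/(2j)$. So
there is a constant $C_1$, independent of $j$, such that
\[
\int|\dot q|^2\leq C_1\quad\mbox{on every segment in }D,\qquad
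\int_{\ell_i\cap D}|\pi_i\dot q|^2\leq C_1j^{-2}\quad(i\leq j).
\]

By the first estimate the leaves are uniformly H\"older on $D$, and a
subsequence converges uniformly. By the second, and by continuity, the
limit has the property that $q(v)-q(v')$ is a multiple of $v-v'$ for
all $v,v'\in D$. For three non-collinear points the three multiples
must agree. Since $n\geq2$ they are all equal, and the limit is
\[
q=q_0-\tfrac12(v-v_0),\qquad Q=Q_0+\tfrac12(v-v_0).
\]
The added kinetic energy has thus forced the leaves towards those of
uniform motion in straight lines.

By (\ref{lag}), on each leaf the integral of
$\ip{\partial_qS-\nabla K_j}{dq}$ around any triangle in $D$ vanishes.
The coefficients converge uniformly, and $\dot q$ converges weakly in
$L^2$ along each side. Hence $\ip{\partial_qS}{dq}$ is closed on the
limit. Its exterior derivative there is
$-\frac14\sum M_{ij}\,dv_i\wedge dv_j$, so $M(z_0)$ is symmetric,
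contrary to assumption. We have arrived at a counterpart of the theorem
of Bialy and Polterovich.

\begin{thm}
Let $S$ be a twist function whose twist matrix is not everywhere
symmetric. For every $\eps>0$ there is a smooth convex function $K$ on
$\R^n$, with $|dK|<\eps$, such that $S+K(Q-q)$ is not of optical type.
\end{thm}

Adding a convex function of $Q-q$ preserves the symmetry of the twist
matrix. Any sufficient condition for convex interpolation which is
preserved by this operation must therefore imply the symmetry
assumption of Bialy and Polterovich.

\begin{thebibliography}{99}

\bibitem{BP} M.\ Bialy and L.\ Polterovich, Hamiltonian systems,
Lagrangian tori and Birkhoff's theorem, {\em Math.\ Ann.} 292 (1992)
619--627.

\bibitem{BI} D.\ Burago and S.\ Ivanov, Boundary distance, lens maps
and entropy of geodesic flows of Finsler metrics, {\em Geom.\ Topol.}
20 (2016) 469--490.

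\bibitem{CFM} S.\ Conti, D.\ Faraco and F.\ Maggi, A new approach to
counterexamples to $L^1$ estimates: Korn's inequality, geometric
rigidity, and regularity for gradients of separately convex functions,
{\em Arch.\ Ration.\ Mech.\ Anal.} 175 (2005) 287--300.

\bibitem{Gole} C.\ Gol\'e, {\em Symplectic Twist Maps: Global
Variational Techniques}, World Scientific, 2001.

\bibitem{KW} K.\ Kazaniecki and M.\ Wojciechowski, Ornstein's
non-inequalities: Riesz product approach, preprint, 2014.

\bibitem{MMS} R.\,S.\ MacKay, J.\,D.\ Meiss and J.\ Stark, Converse KAM
theory for symplectic twist maps, {\em Nonlinearity} 2 (1989) 555--570.

\bibitem{Mather} J.\,N.\ Mather, Action minimizing invariant measures
for positive definite Lagrangian systems, {\em Math.\ Z.} 207 (1991)
169--207.

\bibitem{MPW} R.\,J.\ McCann, B.\ Pass and M.\ Warren, Rectifiability
of optimal transportation plans, {\em Canad.\ J.\ Math.} 64 (2012)
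924--934.

\bibitem{MC} T.\ Mestdag and M.\ Crampin, Involutive distributions and
dynamical systems of second-order type, {\em Differential Geom.\ Appl.}
29 (2011) 747--757.

\bibitem{Minty} G.\,J.\ Minty, Monotone (nonlinear) operators in
Hilbert space, {\em Duke Math.\ J.} 29 (1962) 341--346.

\bibitem{Moser} J.\ Moser, Monotone twist mappings and the calculus of
variations, {\em Ergodic Theory Dynam.\ Systems} 6 (1986) 401--413.

\bibitem{Orn} D.\ Ornstein, A non-inequality for differential operators
in the $L_1$ norm, {\em Arch.\ Rational Mech.\ Anal.} 11 (1962) 40--49.

\end{thebibliography}

\end{document}
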